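# On the strong monodromy conjecture for quasi-ordinary hypersurface singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the strong monodromy conjecture, in its form with multiplicities, for quasi-ordinary hypersurface germs of any dimension. From the contacts between the roots of such a germ $f$ we construct a polynomial which divides the Bernstein–Sato polynomial of $f$ and bounds the poles of its motivic, topological and $p$-adic zeta functions. The germ may be reducible and non-reduced, and no prime or character is excluded. We deduce the multivariable topological conjecture for tuples with quasi-ordinary product, and we read roots of the Bernstein–Sato polynomial of an irreducible germ on its semigroup.

2020 *Mathematics Subject Classification.* Primary 14B05; Secondary 11S40, 14E18, 14F10, 32S40.

## 1. Introduction

The purpose of this paper is to extend to quasi-ordinary hypersurfaces of any dimension a theorem of Loeser on plane curves.

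There are two classical ways of attaching to a hypersurface $f=0$ a finite set of negative rational numbers with multiplicities:

1) Take the real parts of the poles of its zeta functions. The $p$-adic ones count solutions of congruences, the motivic one measures spaces of arcs, and the topological one is a limit of the motivic one.

2) Take the roots of its Bernstein–Sato polynomial $b_f$, which is defined by a differential equation satisfied by $f^s$.

The *strong monodromy conjecture* of Igusa, Denef and Loeser predicts that the first set is contained in the second (see [D 91], [DL 92], [DL 98]). Its form *with multiplicities* predicts that the order of a pole is at most the multiplicity of the corresponding root (see [MTV 09]). Its *weak* form asks only that a pole $s_0$ give an eigenvalue $\exp(2\pi i\,\mathrm{Re}\,s_0)$ of a local monodromy.

The strong conjecture holds for plane curves (Loeser [Lo 88], see also [V 95], [Bl 24]). In higher dimensions it is known for several classes, among them Newton non-degenerate polynomials under non-resonance conditions [Lo 90], semi-quasihomogeneous singularities [BBV 21] and hyperplane arrangements [W 26]. In $n$ variables, it is also known for poles of order $n$ (Nicaise and Xu [NX 16]) and of order $n-1$ (Esterov [E 26]).

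Quasi-ordinary germs are the local models produced by Jung's method, and the natural generalization of plane branches. In the irreducible case, their normalized characteristic exponents encode the embedded topological type (Lipman [L 88], Gau [G 88]). They also define a semigroup (González Pérez [GP 03]), whose analytical invariance was proved directly by Popescu-Pampu [PP 04]. Artal Bartolo, Cassou-Noguès, Luengo and Melle Hernández [ACLM 05] proved the *weak* conjecture for quasi-ordinary germs. To our knowledge, the strong one has remained open for them (see the introduction of [E 26]).

Two difficulties appear beyond the case of curves. A pole may have any order up to the ambient dimension, and it may be invisible on all the generic transversal curves of the singular locus.

We attach to the tree of the roots of $f$ an explicit polynomial $\beta_f$ (definition 3.4), and we compare it with both sides of the conjecture. To show that it divides $b_f$, we integrate $f^s$ along loops in the fibres of the quasi-ordinary projection, and then over a real orthant of the base. Each variable of the orthant contributes one to the order of a pole. The Galois action on the roots shows that the leading period can be chosen non-zero, except in two situations. In the first one, the germ is log canonical for the exponent considered, and a positivity argument applies. In the second one, which we call *exceptional*, the period has a simple zero. The order of the pole of each zeta function then also drops by one.

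Our main theorem is:

**Theorem 9.1** (abridged). *For every quasi-ordinary germ $f$, the polynomial $\beta_f$ divides $b_f$. The poles of the motivic, topological and $p$-adic zeta functions have as real parts roots of the Bernstein–Sato polynomial, and their orders are at most the multiplicities of these roots.*

Its proof gives also the following, whose version without multiplicities was obtained for plane curves by Tan [T 26]:

**Corollary 9.2.** *If $f_1\cdots f_p$ is quasi-ordinary, every element of the Bernstein–Sato ideal of $(f_1,\dots,f_p)$ is a denominator of its multivariable topological zeta function.*

Sections 2 and 3 contain the combinatorics. Sections 5 and 6, on the Bernstein–Sato polynomial, are independent of sections 7 and 8, on zeta functions. The last section compares our situation with that of curves.

## 2. The quasi-ordinary germs and their trees

This section attaches a decorated tree to a quasi-ordinary germ.

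We write $x=(x_1,\dots,x_d)$. The coordinates of a vector $\lambda\in\mathbf Q^d$ are denoted $\lambda^i$, and vectors are ordered componentwise. If $I\subset\{1,\dots,d\}$, then $\lambda^I$ is obtained by replacing with $0$ the coordinates outside $I$.

**Definition 2.1.** A germ $f\in\mathbf C\{x,y\}$ vanishing at $0$ is **quasi-ordinary** in the coordinates $(x,y)$ if $f=\mathrm{unit}\cdot x^aF$, where $a\in\mathbf N^d$ and $F$ is either $1$ or a Weierstrass polynomial in $y$ whose reduced polynomial has as discriminant a monomial times a unit.

By the Jung–Abhyankar theorem [A 55], there is an integer $n\ge1$ such that
$$F=\prod_{\xi\in R}(y-\xi)^{m_\xi},\qquad R\subset\mathbf C\{x_1^{1/n},\dots,x_d^{1/n}\},\quad m_\xi\ge1 .$$
For distinct roots one has $\xi-\xi'=x^{\lambda(\xi,\xi')}\cdot\mathrm{unit}$, where the *contact* $\lambda(\xi,\xi')$ is non-zero. Put $\lambda(\xi,\xi)=\infty$. Among the contacts of three roots, two are equal and the third is at least as large.

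A **cluster** is a set of the form $\{\xi'\in R:\lambda(\xi,\xi')\ge\lambda(\xi,\xi'')\}$. Two clusters are nested or disjoint. The singletons are the **leaves**, and the other clusters are the **nodes**. The maximal clusters strictly contained in a node are its **children**. We add a vertex $o$, whose only child is $R$ (it has none if $F=1$). We call $o$ and the nodes the **inner vertices**, and we write $v^-$ for the parent of a cluster $v$. This is the tree of Kuo and Lu [KL 77]; for its quasi-ordinary versions see [GG 05].

For a cluster $v$, let $M_v=\sum_{\xi\in v}m_\xi$, and let $\theta_v$ be the arithmetic mean of its elements. For a node $v$, let $\lambda_v$ be the smallest contact between its elements. Put $\lambda_o=0$, $N_o=a$ and $N_v=N_{v^-}+M_v(\lambda_v-\lambda_{v^-})$. By induction, for any $\xi\in v$:
$$N_v=a+\sum_{\xi'\notin v}m_{\xi'}\lambda(\xi,\xi')+M_v\lambda_v. \tag{1}$$
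For an inner vertex $u$ and a cluster $v$, define:
$$\ell_u^i(s)=1+\lambda_u^i+sN_u^i,\qquad \delta_v(s)=1+sM_v .$$
For a node $v$, one has:
$$\ell_v-\ell_{v^-}=\delta_v\cdot(\lambda_v-\lambda_{v^-}). \tag{2}$$

If $w$ is a child of the node $v$ and $\xi\in w$, the value $c_w$ of $(\xi-\theta_v)/x^{\lambda_v}$ at $0$ depends only on $w$. Distinct children give distinct values. Put $P_v(z)=\prod_w(z-c_w)^{M_w}$. Substituting in each factor of $f$ and using (1), we get:
$$f(x,\theta_v+x^{\lambda_v}z)=x^{N_v}U_v(x,z),\qquad U_v(0,z)\in\mathbf C^*\cdot P_v(z), \tag{3}$$
where $U_v$ is holomorphic in $(x^{1/n},z)$ near $\{0\}\times\mathbf C$.

We say that $f$ is **$I$-pure** if, for $j\notin I$, the $j$-th coordinates of $a$ and of all contacts vanish and the roots involve only integral powers of $x_j$.

Fix $I$ and $\xi\in R$. Take a small point $x^0$ with $x^0_i=0$ exactly for $i\in I$, and choose branches of $x_j^{1/n}$ near it for $j\notin I$. Let $f_Q$ be the germ of $f$ at $Q=(x^0,\xi(x^0))$, in translated coordinates.

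**Lemma 2.2.** *The germ $f_Q$ is quasi-ordinary and $I$-pure. Its roots are $\xi$ and the $\xi'$ with $\lambda(\xi,\xi')^I\neq0$. Its clusters are the clusters $v$ of $f$ which consist of such roots and are either leaves or satisfy $\lambda_v^I\ne\lambda_{v^-}^I$. For $i\in I$, the numbers $\lambda^i$ and $N^i$ attached to such a cluster, or to its parent, are the same for $f_Q$ as for $f$.*

**Proof:** The $x_j$ with $j\notin I$, and the factors $y-\xi'$ with $\lambda(\xi,\xi')^I=0$, are units at $Q$. So $a$ and the remaining contacts are replaced by $a^I$ and $\lambda(\xi',\xi'')^I$. The rest follows from the definitions. □

## 3. The exceptional nodes

This section draws numerical consequences from the Galois action on the roots, and defines $\beta_f$.

Let $G=G^1\times\dots\times G^d$, where $G^i$ multiplies $x_i^{1/n}$ by the $n$-th roots of unity. It acts on the tree, preserving $\lambda$, $M$ and $N$, and $g\theta_v=\theta_{gv}$. Let $G_v$ be the stabilizer of $v$. If $v$ is a node, define $\chi_v$ by $gx^{\lambda_v}=\chi_v(g)x^{\lambda_v}$. Then, for every child $w$ of $v$:
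$$c_{gw}=\chi_v(g)\,c_w\qquad(g\in G_v). \tag{4}$$

Fix a real number $\alpha>0$. For an inner vertex $u$, put:
$$I_u=\{i:\ \ell_u^i(-\alpha)=0\}.$$

**Lemma 3.1.** *Let $v$ be a node with $\alpha M_v\ge2$. Suppose that $\lambda_v^i=p/q>0$ in lowest terms and that $\ell^i_v(-\alpha)\ge0$. Then $G^i\subset G_v$, and $G^i$ acts on the $c_w$ through the full group of $q$-th roots of unity. In particular, $v$ has at least $q$ children. Moreover $\alpha M_v\le1+q/p$, and equality implies $N_v^i=M_v\lambda_v^i$.*

**Proof:** Write $\lambda=\lambda_v^i$. By (1), $1+\lambda\ge\alpha N_v^i\ge\alpha M_v\lambda$, which gives the last assertion.

Suppose that the $G^i$-orbit of $v$ has $e\ge2$ elements. The subgroup of index $e$ fixes $\theta_v$, so the exponents of $x_i$ in $\theta_v$ lie in $\frac1e\mathbf Z$. If $g\in G^i$ and $gv\ne v$, then $\theta_v-g\theta_v=x^{\lambda'}\cdot\mathrm{unit}$, where $\lambda'$ is the contact between the roots in $v$ and those in $gv$. The monomial $x^{\lambda'}$ therefore occurs in $\theta_v$ and is moved by $g$, whence $\lambda'^{\,i}\ge1/e$. Now (1) gives
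$$N_v^i\ge M_v\Big(\lambda+\frac{e-1}{e}\Big)\ge M_v\Big(\lambda+\frac12\Big).$$
So $\alpha M_v\le(1+\lambda)/(\lambda+\frac12)<2$, a contradiction.

Thus $G^i\subset G_v$. We conclude by (4), since at least one $c_w$ is non-zero. □

**Definition 3.2.** A node $v$ is **exceptional** (for $\alpha$) if none of its children $w$ satisfies $\alpha M_w=1$, and if for some index $i$ and some integer $q\ge1$ it has at most $q+1$ children and
$$\lambda_v^i=1/q,\qquad N_v^i=M_v/q,\qquad\alpha M_v=q+1 .$$

In this case $i\in I_v$. By lemma 3.1, $G^i$ fixes $v$, and:
$$P_v(z)=(z-z_0)^{M_0}\big((z-z_0)^q-c\big)^{M_1},\qquad c\ne0,\quad M_1\ge1. \tag{5}$$
If $q\ge2$, then $z_0=0$ and $M_0\ge0$. If $q=1$, then $M_0\ge1$ and $M_0\ne M_1$. In all cases $0<\alpha M_1<2$, and none of $\alpha M_0$, $\alpha M_1$, $\alpha M_v$ is equal to $1$.

**Lemma 3.3.** *Let $v$ be a node with $k$ children, such that $\lambda_v^i>0$ for some $i\in I_v$. Then one of the following holds:*

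*(a) $\alpha M_v$ is not an integer $\ge k$;*

*(b) some child $w$ satisfies $\alpha M_w=1$;*

*(c) $v$ is exceptional.*

**Proof:** Suppose that $\alpha M_v$ is an integer $\ge k$. By lemma 3.1,
$$\max(2,q)\le k\le\alpha M_v\le1+q/p .$$
If $p\ge2$, this forces $q\ge p$, hence $q\ge3$, which contradicts $q\le1+q/2$. So $p=1$ and $\alpha M_v\in\{q,q+1\}$. If $\alpha M_v=q$, the $k=q$ children form one orbit and (b) holds. If $\alpha M_v=q+1$, then $N_v^i=M_v/q$, and (b) or (c) holds. □

Call a cluster $v$ **resonant** if $\alpha M_v=1$. For a resonant node, (2) gives $I_v=I_{v^-}$. Call a resonant cluster **critical** if it is a leaf, or if $\lambda_v^i\ne\lambda_{v^-}^i$ for some $i\in I_{v^-}$.

**Definition 3.4.** Let $\mu(\alpha)$ be the largest of the following integers:

(i) $|I_u|$, for the inner vertices $u$ which are not exceptional;

(ii) $|I_u|-1$, for the exceptional nodes $u$;

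(iii) $|I_{v^-}|+1$, for the critical clusters $v$.

It vanishes except for finitely many rational $\alpha$. We put $\beta_f(s)=\prod_{\alpha>0}(s+\alpha)^{\mu(\alpha)}$.

## 4. A reminder on zeta functions and Bernstein–Sato polynomials

For details on the following notions, see [D 91], [DL 92] and [DL 98].

The local (non-equivariant) *motivic zeta function* is
$$Z_{\rm mot}(T)=\int T^{\operatorname{ord}f}.$$
The integral is taken over the arcs centred at $0$, with $\mathbf C[[t]]$ of measure $1$. Its coefficients are taken in the completed Grothendieck ring of varieties, and $\mathbf L$ is the class of the affine line.

The local *topological zeta function* is
$$Z_{\rm top}(s)=\sum_J\chi\big(E_J^\circ\cap\pi^{-1}(0)\big)\prod_{j\in J}\frac1{\nu_j+sN_j}.$$
Here $\pi$ is an embedded resolution with strata $E_J^\circ$, and $N_j$, $\nu_j-1$ are the orders of $f$ and of the Jacobian along its divisors. If $Z_{\rm mot}$ is a rational function $Z(\mathbf L,T)$ of $\mathbf L$ and $T$, the resolution formula of [DL 98] gives $Z_{\rm top}(s)=\lim_{L\to1}Z(L,L^{-s})$.

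Let $K$ be a finite extension of $\mathbf Q_p$, with a fixed embedding in $\mathbf C$. For a polynomial $f$ over $K$, a unitary character $\chi$ of $K^*$ and a locally constant function $\varphi$ with compact support, the *$p$-adic zeta function* is
$$Z_{\varphi,\chi}(s)=\int\varphi\,\chi(f)\,|f|^s .$$

We call a polynomial $b(s)$ **admissible** for a germ $f$ if
$$b(s)f^s=\mathcal P(s)(hf^s) \tag{6}$$
for some holomorphic differential operator $\mathcal P(s)$, polynomial in $s$, and some germ $h$ vanishing on $f^{-1}(0)$. The *Bernstein–Sato polynomial* $b_f$ is the monic generator of the ideal of polynomials obtained with $h=f$. The global Bernstein–Sato polynomial of a polynomial is the least common multiple of those of its germs.

An admissible polynomial remains admissible at all nearby points. By the Nullstellensatz, $|h|\le C|f|^{\epsilon}$ near $0$, for some $\epsilon>0$.

The **$\alpha$-order** of a meromorphic function of $s$ is the largest order of its poles on the line $\mathrm{Re}\,s=-\alpha$. We shall use the following standard fact.

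**Lemma 4.1.** *Let $\Delta$ be a rational polyhedron containing no line, some of whose inequalities may be strict. Let $\ell(s)$ be a real linear form, affine in $s$, which is positive for $s\ge0$ on the edges of the recession cone of $\Delta$. Let $\Lambda$ be a lattice, $\psi$ a unitary character of $\Lambda$, and $L>1$. Then the $\alpha$-order of*
$$\sum_{r\in\Delta\cap\Lambda}\psi(r)L^{-\langle\ell(s),r\rangle}$$
*is at most the number of edges on which $\ell(-\alpha)$ vanishes.*

**Proof:** Choose a lattice vector $\rho$ on each edge. The set $\Delta\cap\Lambda$ is a finite union of translates of the semigroup they generate. Its generating series is thus the Hilbert series of a finitely generated graded module over a polynomial ring with one variable per edge. So $\prod_\rho(1-\psi(\rho)L^{-\langle\ell(s),\rho\rangle})$ is a denominator. □

## 5. Integrals along loops

This section produces multiple roots of admissible polynomials in cases (a) and (c) of lemma 3.3. Detecting roots by periods goes back to Malgrange [M 74], and is the method of [Lo 88] and [Bl 24]. Part 1) below is a variant of the non-exactness statement of Deligne and Mostow [DM 86] used for curves.

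Let $v$ be a node. Call a loop $\mathcal C$ in $\mathbf C\setminus\{c_w\}$ *balanced* if $P_v$ has a continuous logarithm along it. Its *period* is the entire function $\oint_{\mathcal C}P_v^s\,dz$.

**Lemma 5.1.** *1) If $v$ has $k$ children and $\alpha M_v$ is not an integer $\ge k$, some balanced loop has a period which does not vanish at $-\alpha$.*

*2) If $v$ is exceptional, some balanced loop has a period with a simple zero at $-\alpha$.*

**Proof:** 1) Suppose that all the periods vanish at $-\alpha$. Then $P_v^{-\alpha}dz=dH$ on the connected infinite cyclic covering defined by $\log P_v$. The numbers $\alpha M_w$ are not all integers, as their sum would then be an integer $\ge k$. So a generator of the deck group multiplies $P_v^{-\alpha}$ by some $\zeta\ne1$. After adding a constant to $H$, it also multiplies $H$ by $\zeta$. Hence
$$H=\psi(z)\,P_v^{-\alpha}\prod_w(z-c_w),$$
where $\psi\ne0$ is single-valued with moderate growth, and therefore rational.

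If $\psi$ had a pole at $c_w$, then $H$ would have order at most $-\alpha M_w<0$ there. Its derivative would have order less than $-\alpha M_w$, which is impossible. So $\psi$ is a polynomial.

At infinity, $H$ has degree $e=\deg\psi+k-\alpha M_v$, which is non-zero by hypothesis. Then $H'$ has degree $e-1=-\alpha M_v$. This gives $\deg\psi+k=1$, contradicting $k\ge2$.

2) By an affine change of $z$, we may take $z_0=0$ and $c=1$ in (5). The Pochhammer loop around $0$ and $1$ in the plane of $t=z^q$ lifts to a balanced loop. Put $A=(1+M_0s)/q$ and $B=1+M_1s$. Up to nowhere vanishing entire factors, the period is
$$\oint t^{A-1}(1-t)^{B-1}dt,\qquad\text{that is,}\qquad\frac1{\Gamma(1-A)\,\Gamma(1-B)\,\Gamma(A+B)} .$$
The function $A+B=(q+1+M_vs)/q$ has a simple zero at $-\alpha$. At that point $B=1-\alpha M_1$ and $A=-B$ lie in $(-1,1)$, so the other two factors are finite and non-zero. □

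**Proposition 5.2.** *Let $f$ be $I$-pure, let $v$ be a node with $I_v=I$, and let $b$ be admissible. In case 1) of lemma 5.1, $b$ vanishes at $-\alpha$ to order at least $|I|$. In case 2), it vanishes to order at least $|I|-1$.*

**Proof:** Put $m=|I|\ge1$ and $\sigma=s+\alpha$. Let $x''$ be the variables outside $I$. Let $V$ be a small open box around $0$ in $\mathbf R^d$, and let $V_+$ be its part where $x_i>0$ for all $i\in I$.

Take the loop $\mathcal C$ of lemma 5.1. For $x\in V_+$, put $\mathcal C_x=\theta_v(x)+x^{\lambda_v}\mathcal C$. By (3), $f$ has a continuous logarithm on the union of these loops.

Let $\varphi$ be a finite sum of products of a function in $C_c^\infty(V)$ by a holomorphic function of $(x,y)$. Since $\lambda_v^i+sN_v^i=\sigma N_v^i-1$ for $i\in I$, we have:
$$\mathcal J(\varphi,s):=\int_{V_+}\oint_{\mathcal C_x}\varphi f^s\,dy\,dx=\int_{V_+}\prod_{i\in I}x_i^{\sigma N_v^i-1}\oint_{\mathcal C}\varphi\,U_v^s\,dz\,dx. \tag{7}$$
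All these $N_v^i$ are positive, so $\mathcal J$ is holomorphic for $\mathrm{Re}\,\sigma>0$.

For $\mathrm{Re}\,s$ large we may integrate by parts. Indeed, a derivative in $y$ has zero integral along $\mathcal C_x$. A derivative in $x_j$ commutes with $\oint_{\mathcal C_x}$, by Cauchy's theorem. Finally, there is no boundary term on $x_i=0$, because $N_v^i>0$. So (6) gives, for $\kappa\in C_c^\infty(V)$:
$$b(s)\,\mathcal J(\kappa,s)=\mathcal J(h\,\mathcal P^*(s)\kappa,\,s),$$
where $\mathcal P^*$ is the formal adjoint. On the loops, $|h|\le C\prod_{i\in I}x_i^{\epsilon N_v^i}$. The right-hand side is therefore holomorphic for $\mathrm{Re}\,\sigma>-\epsilon$. Hence $b(s)\mathcal J(\kappa,s)$ stays bounded as $\sigma\to0^+$.

It remains to bound $\mathcal J$ from below. Put $\Pi(x,s)=\oint_{\mathcal C}U_v^s\,dz$. At $x=0$ it is the period of $\mathcal C$ times a nowhere vanishing function. For $s$ near $-\alpha$:
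$$|\Pi(x,s)-\Pi(0,x'',s)|\le C\sum_{i\in I}x_i^{1/n}.$$
Choose a smooth $\kappa''\ge0$ of integral $1$, supported close to $x''=0$, and put $\Pi_0(s)=\int\kappa''\,\Pi(0,x'',s)\,dx''$. If the support is small enough, the order $e$ of $\Pi_0$ at $-\alpha$ is $0$ in case 1), and at most $1$ in case 2).

Let $\kappa_1$ be smooth, with values in $[0,1]$, supported in $[-1,1]$ and equal to $1$ near $0$. Take $\kappa=\kappa''(x'')\prod_{i\in I}\kappa_1(x_i/\rho)$, with $\rho>0$ small. For small $\sigma>0$, (7) gives:
$$|\mathcal J(\kappa,s)|\ \ge\ |\Pi_0(s)|\prod_{i\in I}\int_0^\rho\kappa_1(t/\rho)\,t^{\sigma N_v^i-1}dt\ -\ C'\rho^{1/n}\sigma^{1-m},$$
with $C'$ independent of $\rho$. As $\sigma\to0$, the product is equivalent to $\sigma^{-m}/\prod_{i\in I}N_v^i$. So $\liminf\sigma^{m-e}|\mathcal J(\kappa,s)|>0$, provided that $\rho$ is small enough when $e=1$. Thus $b$ vanishes to order at least $m-e$. □

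## 6. The log canonical case

This section treats the resonant clusters. We begin with a classical consequence of (6). As before, $\sigma=s+\alpha$.

**Lemma 6.1.** *Suppose that $|f|^{2s}$ is integrable on a fixed neighbourhood of $0$ for all $s>-\alpha$. Suppose also that its integral on each smaller neighbourhood is at least a positive constant times $\sigma^{-m}$, as $\sigma\to0^+$. Then every admissible $b$ vanishes at $-\alpha$ to order at least $m$.*

**Proof:** Let $\kappa\ge0$ be smooth, with small support, and equal to $1$ near $0$. By (6) and analytic continuation,
$$b(s)\int\kappa\,|f|^{2s}=\int(\mathcal P^*(s)\kappa)\,h\,|f|^{2s}\qquad(s>-\alpha).$$
The right-hand side is bounded as $\sigma\to0^+$, since $|h|\le C|f|^\epsilon$. □

The first step of the next proof is an elementary instance of the principle, due to Veys [V 95] for curves and to Nicaise and Xu [NX 16] in general, that poles of maximal order occur at the log canonical threshold.

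**Proposition 6.2.** *Let $f$ be $I$-pure, and let $v$ be a resonant cluster with $I_{v^-}=I$. Then every admissible $b$ vanishes at $-\alpha$ to order at least $|I|+1$.*

**Proof:** **1) We show that $\ell_u^i(-\alpha)\ge0$ for all $u$ and $i$, and that $\alpha m_\xi\le1$ for all $\xi$.**

Let $o=u_0,u_1,\dots,u_k=v$ be the path from $o$ to $v$. We have $\delta_{u_j}(-\alpha)\le0$ for $j\ge1$. By (2), the numbers $\ell^i_{u_j}(-\alpha)$ do not increase along $u_0,\dots,u_{k-1}$. They end at $0$ for $i\in I$, and they equal $1$ otherwise. So they are non-negative.

Let $1\le j<k$, and let $w$ be a child of $u_j$ with $\alpha M_w>1$. We claim that $w$ is $G$-conjugate to $u_{j+1}$. Otherwise $\alpha M_{u_j}>2$, and lemma 3.1 applies to $u_j$ and to an index $i$ with $\lambda^i_{u_j}=p/q>0$. One of $c_w$, $c_{u_{j+1}}$ is non-zero. Its $G^i$-orbit has $q$ elements and does not contain the other one. Hence $\alpha M_{u_j}>q+1$, which contradicts lemma 3.1.

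Descending the tree, we see that every cluster $w$ with $\alpha M_w>1$ is conjugate to one of the nodes $u_1,\dots,u_{k-1}$. All the other clusters, and in particular the leaves, satisfy $\delta_w(-\alpha)\ge0$. The assertion follows from (2), by induction from $o$.

**2) We check the hypotheses of lemma 6.1.**

Let $-\alpha<s<0$. By step 1, all the $\ell_u^i(s)$ are positive, and so is $\delta_w(s)$ for every leaf $w$.

Choose measurable branches of the roots. For a root $\xi$, put $\rho=|y-\xi|$ and
$$\Phi_\xi=|x^a|\prod_{\xi'\in R}\max\big(\rho,|x^{\lambda(\xi,\xi')}|\big)^{m_{\xi'}},$$
with $|x^\infty|=0$. By the triangle inequality, $|f|\le C\Phi_\xi$ near $0$, and $|f|\ge C^{-1}\Phi_\xi$ wherever $\xi$ is a root nearest to $y$.

Let $w$ be a cluster containing $\xi$, with the convention $\lambda_w=\infty$ for a leaf. On the region $|x^{\lambda_w}|\le\rho\le|x^{\lambda_{w^-}}|$, formula (1) gives:
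$$\Phi_\xi=|x^{N_{w^-}}|\,\big(\rho/|x^{\lambda_{w^-}}|\big)^{M_w}.$$
Put $r_i=-\log|x_i|$ and $t=\log(|x^{\lambda_{w^-}}|/\rho)$. Up to a constant factor, the integral of $\Phi_\xi^{2s}$ on this region is:
$$\int_{r_i\ge r_0,\ \ 0\le t\le\langle\lambda_w-\lambda_{w^-},r\rangle}\exp\big(-2\langle\ell_{w^-}(s),r\rangle-2\delta_w(s)\,t\big)\,dr\,dt. \tag{8}$$
On the edges of the recession cone, the form $\langle\ell_{w^-},r\rangle+\delta_wt$ takes the values $\ell^i_{w^-}$ and $\ell^i_w$, or $\ell^i_{w^-}$ and $\delta_w$ for a leaf. They are positive, so (8) converges. These regions cover a neighbourhood of $0$, so $|f|^{2s}$ is integrable.

For the lower bound take $w=v$, and impose also $t\ge t_0$. For $r_0$ and $t_0$ large, the region lies in any given neighbourhood of $0$. In the $|I|+1$ variables $(r_i)_{i\in I}$ and $t$, the exponent in (8) is
$$-2\sigma\Big(\sum_{i\in I}N^i_{v^-}r_i+M_vt\Big).$$
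The domain of these variables contains a translate of a cone with non-empty interior, because $v$ is a leaf or $\lambda_v-\lambda_{v^-}$ is a non-zero vector supported on $I$. By homogeneity, the integral is at least a positive constant times $\sigma^{-|I|-1}$. □

## 7. The motivic zeta function

This section computes $Z_{\rm mot}$ and bounds its poles. Other formulas are given in [ACLM 05] and [GPGV 14], and cancellations of candidate poles are an essential part of [ACLM 05]. The formula below is arranged so as to control the orders.

For $r\in\mathbf Z^d$, let $g_r=(e^{2\pi ir_1/n},\dots,e^{2\pi ir_d/n})\in G$. Put $\Lambda_v=\{r\in\mathbf Z^d:g_r\in G_v\}$. For $\rho\in\frac1n\mathbf Z$, put $\rho^+=\lfloor\rho\rfloor+1-\rho$ and
$$D_v(\rho)=\mathbf L^{\rho}\int_{\operatorname{ord}y>\rho}\big(T^{M_v(\operatorname{ord}y-\rho)}-1\big)\,dy=\mathbf L^{-\rho^+}\Big(\frac{(1-\mathbf L^{-1})T^{M_v\rho^+}}{1-\mathbf L^{-1}T^{M_v}}-1\Big).$$
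This function is $1$-periodic in $\rho$. We write $T=\mathbf L^{-s}$, and $r>0$ means that all $r_i$ are positive.

**Proposition 7.1.** *One has:*
$$\frac{Z_{\rm mot}}{(1-\mathbf L^{-1})^{d}}=\mathbf L^{-1}\sum_{r>0}\mathbf L^{-\langle\ell_o,r\rangle}+\sum_vE_v, \tag{9}$$
*where $v$ runs through representatives of the $G$-orbits of clusters, and*
$$E_v=\sum_{r\in\Lambda_v,\ r>0}\Big(\mathbf L^{-\langle\ell_{v^-},r\rangle}D_v(\langle\lambda_{v^-},r\rangle)-\mathbf L^{-\langle\ell_v,r\rangle}D_v(\langle\lambda_v,r\rangle)\Big).$$
*The second term is omitted if $v$ is a leaf.*

**Proof:** Fix an arc $x$ of order $r>0$, and $n$-th roots of its components. The roots $\xi$ become Puiseux series, on which the Galois generator $t^{1/n}\mapsto e^{2\pi i/n}t^{1/n}$ acts as $g_r$. Put
$$B_v=\{y\in t\mathbf C[[t]]:\ \operatorname{ord}(y-\theta_v)>\langle\lambda_{v^-},r\rangle\}.$$
One may replace $\theta_v$ here by any element of $v$. These sets are nested like the clusters, and disjoint clusters give disjoint sets. As $B_v=B_{g_rv}$, the set $B_v$ is empty unless $r\in\Lambda_v$. If $r\in\Lambda_v$, then $\theta_v\in t\mathbf C[[t]]$ and $B_v$ is a ball centred at $\theta_v$.

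Let $\tau_v=\min(\operatorname{ord}(y-\theta_v),\langle\lambda_v,r\rangle)$. If $v$ is the smallest cluster with $y\in B_v$, then $\operatorname{ord}(y-\xi)=\tau_v$ for all $\xi\in v$. So, by (1),
$$\operatorname{ord}f=\langle N_{v^-},r\rangle+M_v(\tau_v-\langle\lambda_{v^-},r\rangle).$$
For the larger clusters $w$ one has $\tau_w=\langle\lambda_w,r\rangle$. This gives the telescoping identity:
$$T^{\operatorname{ord}f}=T^{\langle a,r\rangle}+\sum_{v:\ y\in B_v}T^{\langle N_{v^-},r\rangle}\Big(T^{M_v(\tau_v-\langle\lambda_{v^-},r\rangle)}-1\Big).$$
The integral over $B_v$ of the term indexed by $v$ is
$$\mathbf L^{-\langle\lambda_{v^-},r\rangle}T^{\langle N_{v^-},r\rangle}D_v(\langle\lambda_{v^-},r\rangle)-\mathbf L^{-\langle\lambda_v,r\rangle}T^{\langle N_v,r\rangle}D_v(\langle\lambda_v,r\rangle).$$

It remains to let $x$ vary. Write $x_j=X_j^nt^{r_j}(1+x_{j,1}t+\cdots)$, with $X\in(\mathbf C^*)^d$. For $r\in\Lambda_v$, the coefficients of the arc $\theta_v$ are $G_v$-invariant regular functions of $X$ and of the $x_{j,k}$. The substitution $y=\theta_v+y'$ gives a bijection from
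$$\big((\mathbf C^*)^d/G_v\big)\times\{(x_{j,k})\}\times\{\operatorname{ord}y'>\langle\lambda_{v^-},r\rangle\}$$
onto the set of arcs $(x,y)$ with $\operatorname{ord}x=r$ and $y\in\bigcup_gB_{gv}$. It induces bijective morphisms on truncations, if $x$ is truncated at a sufficiently higher order than $y$.

The first factor is a $d$-dimensional torus. So each orbit of clusters contributes once, with the factor $(1-\mathbf L^{-1})^d\,\mathbf L^{-r_1-\dots-r_d}$. Summing over $r$ gives (9). □

Thus $Z_{\rm mot}$ is a rational function of $\mathbf L$ and $T$, with a product of binomials $1-\mathbf L^{-\nu}T^N$ ($\nu>0$, $N\ge0$) as a denominator. We may replace $\mathbf L$ by a real number $L>1$.

**Proposition 7.2.** *For all $L>1$, the $\alpha$-order of $Z_{\rm mot}(L,L^{-s})$ is at most $\mu(\alpha)$.*

**Proof:** Call a series $\sum_{r>0}A(r,s)L^{-\langle\ell_u,r\rangle}$, with $A$ periodic in $r$, a *series of type $u$*. Summing geometric series, we see that its $\alpha$-order exceeds that of its coefficients by at most $|I_u|$. The functions $D_v$ have only simple poles, on the line $\mathrm{Re}\,s=-1/M_v$.

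**1) The resonant clusters.** If $v$ is critical, the $\alpha$-order of $E_v$ is at most $|I_{v^-}|+1\le\mu(\alpha)$.

If $v$ is resonant but not critical, it is a non-exceptional node, and $I=I_v=I_{v^-}$ satisfies $\lambda_v^I=\lambda_{v^-}^I$. Sum the integral over $B_v$ according to $\tau=\operatorname{ord}(y-\theta_v)$. This writes $E_v$ as the sum of series of types $v^-$ and $v$ with entire coefficients, and of
$$(1-L^{-1})\sum_{\langle\lambda_{v^-},r\rangle<\tau\le\langle\lambda_v,r\rangle}L^{-\langle\ell_{v^-},r\rangle-\delta_v\cdot(\tau-\langle\lambda_{v^-},r\rangle)} .$$
The edges of the cone of summation are spanned by $(e_i,\lambda^i_{v^-})$ and $(e_i,\lambda_v^i)$, where $(e_i)$ is the canonical basis. The exponent takes on them the values $\ell^i_{v^-}$ and $\ell^i_v$. For $i\in I$ the two edges coincide, so exactly $|I|$ edges give a zero at $-\alpha$. By lemma 4.1, the $\alpha$-order of $E_v$ is at most $|I_v|\le\mu(\alpha)$.

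**2) The other terms.** Split every non-resonant $E_v$ into its two parts, and group the remaining terms of (9) according to the orbits of inner vertices. For each $u$ we get one series $Z_u$ of type $u$, whose coefficients have $\alpha$-order $0$. Its $\alpha$-order is at most $|I_u|$, which suffices if $u$ is not exceptional.

**3) The exceptional nodes.** Let $u$ be exceptional, with $i,q,M_0,M_1$ as in (5). Neither $u$ nor its children are resonant. Write $\rho=\langle\lambda_u,r\rangle$, so that $\chi_u(g_r)=e^{2\pi i\rho}$.

By (4) and (5), $\rho\in\frac1q\mathbf Z$ for all $r\in\Lambda_u$. The child corresponding to $z_0$, if there is one, is fixed by $G_u$. The other children form one orbit, with lattice $\{r\in\Lambda_u:\rho\in\mathbf Z\}$. Hence:
$$Z_u=\sum_{r\in\Lambda_u,\ r>0}L^{-\langle\ell_u,r\rangle}\,\pi(\rho),\qquad\pi(\rho)=D_0(\rho)+\mathbf 1_{\rho\in\mathbf Z}\,D_1(\rho)-D_u(\rho).$$
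Here $D_0$ and $D_1$ are formed with the multiplicities $M_0$ and $M_1$. The function $\pi$ depends only on $q,M_0,M_1$.

As $G^i\subset G_u$, we have $e_i\in\Lambda_u$. We may therefore sum first over $r_i$, which gives one of the series
$$S_j=\sum_{k\ge1}L^{-k\ell_u^i}\,\pi\Big(\frac{k+j}q\Big),\qquad0\le j<q .$$
The index $j$ depends periodically on the other coordinates of $r$. Summing over these adds at most $|I_u|-1$ to the $\alpha$-order. Since $S_j-L^{j\ell_u^i}S_0$ is a finite sum, it suffices to prove that $S_0$ has $\alpha$-order $0$.

Apply (9) to the plane curve $y^{M_0}(y^q-x)^{M_1}$. Its tree has one node, whose series is precisely $S_0$. Its series $Z_o$ has poles only on $\mathrm{Re}\,s=-1/M_u$. The curve is given by a monomial in the coordinates $(y,\,y^q-x)$, so its zeta function has poles only where $1+M_0\mathrm{Re}\,s=0$ or $1+M_1\mathrm{Re}\,s=0$. None of these lines is $\mathrm{Re}\,s=-\alpha$. □

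## 8. The $p$-adic zeta functions

This section proves the same bound over every $p$-adic field $K$. We write $\omega=\chi\,|\cdot|^s$.

**Proposition 8.1.** *Let $f\in K[x,y]$ be quasi-ordinary at $0$ in the coordinates $(x,y)$. If $\varepsilon>0$ is small enough, and $\varepsilon'>0$ is small enough with respect to $\varepsilon$, then for every $\alpha$ the $\alpha$-order of*
$$\int_{|x_j|\le\varepsilon',\ |y|\le\varepsilon}\omega(f)\,dx\,dy$$
*is at most $\mu(\alpha)$.*

**Proof:** The roots are algebraic over $K(x)$. So their coefficients lie in a finite extension of $K$, and they converge $p$-adically near $0$.

Cut the domain by writing $x_j=\gamma_jX_j^n$, where $\gamma_j$ runs through representatives of $K^*/(K^*)^n$ and $X$ through a polydisc. On each piece, $dx$ becomes a constant times $\prod_j|X_j|^{n-1}dX$.

Fix $\gamma$ and $n$-th roots of the $\gamma_j$. The roots of $F$ become power series in $X$, and $\mathrm{Gal}(\overline K/K)$ acts on the tree through their coefficients. Call a cluster *rational* if it is fixed by this action. This is equivalent to $\theta_v\in K\{X\}$. For a rational node, (3) becomes
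$$f(x,\theta_v+X^{n\lambda_v}z)=X^{nN_v}\big(\tilde P_v(z)+\text{terms vanishing at }X=0\big),\qquad\tilde P_v\in K[z].$$
The roots $\tilde c_w$ of $\tilde P_v$ have multiplicities $M_w$, and $\tilde c_w\in K$ exactly when $w$ is rational.

**1) Decomposition of the fibres.** Take $\varepsilon$ so small that $\omega$ is constant on the unit factor of $f$. Choose a small $\eta\in|K^*|$, and then $\varepsilon'$ small with respect to $\eta$ and $\varepsilon$. Put $\eta_R=\varepsilon$, and $\eta_v=\eta$ for $v\ne R$. For a rational cluster $v$, consider the discs in $K$:
$$O_v=\{|y-\theta_v|\le\eta_v|X^{n\lambda_{v^-}}|\}\ \supset\ O'_v=\{|y-\theta_v|\le\eta^{-1}|X^{n\lambda_v}|\},$$
where $O'_v$ is empty for a leaf. The disc $|y|\le\varepsilon$ is the disjoint union of the *annuli* $O_v\setminus O'_v$ and of the *cores* $O'_v\setminus\bigcup_wO_w$, where $w$ runs through the rational children of $v$. (If $F=1$, the proposition is immediate.)

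Put $W_u=\omega(X^{nN_u})\,|X^{n\lambda_u}|$. In the coordinate $z$, a core is the fixed compact set defined by $|z|\le\eta^{-1}$ and $|z-\tilde c_w|>\eta$. The polynomial $\tilde P_v$ does not vanish on it, so $\omega(f)=\omega(X^{nN_v}\tilde P_v(z))$ there. The integral over the core is $W_v$ times an entire function of $s$.

On an annulus, the quotients $(y-\xi)/(y-\theta_v)$ for $\xi\in v$, and $(y-\xi)/(\theta_v-\xi)$ for $\xi\notin v$, are close to $1$. Hence, for some $k_v\in K^*$:
$$\omega(f)=\omega\big(k_v\,X^{n(N_{v^-}-M_v\lambda_{v^-})}(y-\theta_v)^{M_v}\big). \tag{10}$$
The constant $k_v$ is the leading coefficient of $\tilde P_v$ when $v$ is a node. It is also the first non-zero Taylor coefficient of $\tilde P_{v^-}$ at $\tilde c_v$ when $v^-$ is a node. The integral over the annulus is:
$$W_{v^-}\int_{|z|\le\eta_v}\omega(k_vz^{M_v})\,dz-W_v\int_{|z|\le\eta^{-1}}\omega(k_vz^{M_v})\,dz, \tag{11}$$
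without the second term for a leaf.

**2) The orders.** The two integrals in (11) have at most simple poles, on $\mathrm{Re}\,s=-1/M_v$. The integral of $W_u\prod_j|X_j|^{n-1}$ over the polydisc is a product of $d$ factors, the $j$-th of which has at most simple poles, on $\mathrm{Re}\,\ell_u^j(s)=0$.

So the annulus of a critical cluster contributes an $\alpha$-order at most $|I_{v^-}|+1$.

For a resonant non-critical $v$, integrate (10) first over the unit parts of the $X_j$ and of $y-\theta_v$. The result is zero, or an entire function times a series as in lemma 4.1, indexed by their valuations. Up to rescaling $r$ by $n$, the recession cone and the linear form are those of step 1 of proposition 7.2. So the $\alpha$-order is at most $|I_v|$.

Group all the other terms according to their factor $W_u$. The group of $u$ has $\alpha$-order at most $|I_u|$, which suffices if $u$ is not exceptional.

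**3) The exceptional nodes.** Let $u$ be exceptional and rational, with $i$ and $q$ as in (5). Adding its core and the adjacent terms of (11), we find that the coefficient of $W_u$ is:
$$\int_{|z|\le\eta^{-1}}\big(\omega(\tilde P_u(z))-\omega(k_uz^{M_u})\big)\,dz. \tag{12}$$
The integrand vanishes for $|z|>\eta^{-1}$.

Fix the $\gamma_j$ with $j\ne i$. The series $\theta_u$ involves only integral powers of $x_i$, so the rationality of $u$ does not depend on $\gamma_i$. By (5) and the equality $N_u^i=M_u/q$, we have $X_i^{nN_u^i}\tilde P_u(z)=f_0(x_i,X_i^{n/q}z)$, where
$$f_0(x_i,Y)=k\,(Y-z_1x_i)^{M_0}\big((Y-z_1x_i)^q-c_1x_i\big)^{M_1}.$$
Here $kc_1\ne0$, $z_1=0$ if $q\ge2$, and the three constants do not depend on $\gamma_i$. They lie in $K$, because $f_0$ has coefficients in $K$ and $M_0\ne M_1$ if $q=1$.

Multiply (12) by the $i$-th factor of $W_u$, integrate over $X_i$ and sum over $\gamma_i$. We obtain:
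$$\int_{|x_i|\le\varepsilon'}\int_{|Y|\le1}\big(\omega(f_0(x_i,Y))-\omega(kY^{M_u})\big)\,dY\,dx_i .$$
After a polynomial automorphism of $K^2$, the function $f_0$ is a monomial with exponents $M_0,M_1$. As none of $\alpha M_0,\alpha M_1,\alpha M_u$ equals $1$, this integral has $\alpha$-order $0$. The other $d-1$ variables contribute at most $|I_u|-1$. □

## 9. The main results

The germs considered in this section may be reducible and non-reduced, and $d\ge1$ is arbitrary.

**Theorem 9.1.** *Let $f\in\mathbf C\{x,y\}$ be a quasi-ordinary germ.*

*1) The polynomial $\beta_f$ divides every admissible polynomial. In particular, it divides $b_f$.*

*2) For some integer $N\ge1$, the series $Z_{\rm mot}(T)\prod_\alpha(1-\mathbf L^{-N\alpha}T^N)^{\mu(\alpha)}$ is a polynomial in $T$.*

*3) The function $\beta_f(s)Z_{\rm top}(s)$ is a polynomial, and hence so is $b_f(s)Z_{\rm top}(s)$.*

*Let now $f\in K[x,y]$ be a polynomial over a $p$-adic field. Suppose that it is quasi-ordinary, in the translated coordinates $(x,y)$, at each of its zeros in the support of $\varphi$.*

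*4) For every $\chi$, the order of a pole $s_0$ of $Z_{\varphi,\chi}$ is at most the multiplicity of $\mathrm{Re}\,s_0$ as a root of the global Bernstein–Sato polynomial of $f$.*

Part 4) applies to every $\varphi$ when $f$ is monic in $y$ with monomial discriminant. It applies to every $\varphi$ supported close to $0$ when $f$ is quasi-ordinary at $0$. Indeed, the reduced Weierstrass polynomial at a nearby point divides the one at $0$.

For a tuple $(f_1,\dots,f_p)$ of germs vanishing at $0$, the *Bernstein–Sato ideal* consists of the $b\in\mathbf C[s_1,\dots,s_p]$ such that $b\prod f_j^{s_j}=\mathcal P\prod f_j^{s_j+1}$ for some operator $\mathcal P$, polynomial in the $s_j$. The multivariable topological zeta function is defined as in section 4, with one variable for each $f_j$. The next result proves, for the tuples considered and with multiplicities, the local form of conjecture 1.17 of Budur [B 15].

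**Corollary 9.2.** *If $f_1\cdots f_p$ is quasi-ordinary, then $b\cdot Z_{\rm top}(s_1,\dots,s_p)$ is a polynomial for every $b$ in the Bernstein–Sato ideal.*

Suppose now that $f$ is an irreducible quasi-ordinary Weierstrass polynomial, with characteristic exponents $A_1<\dots<A_J$. Let $n_k$ be the order of $A_k$ modulo $\mathbf Z^d+\mathbf ZA_1+\dots+\mathbf ZA_{k-1}$. The semigroup of $f$ is generated by $\mathbf N^d$ and by the vectors
$$\overline A_1=A_1,\qquad\overline A_k=n_{k-1}\overline A_{k-1}+A_k-A_{k-1}$$
(see [GP 03], [PP 04]). Whenever $A_k^i\neq0$, put:
$$\alpha_k^i=\frac{1+A_k^i}{n_k\cdots n_J\,\overline A_k^{\,i}} .$$

**Corollary 9.3.** *Fix $k$ and $\alpha$, and let $I=\{i:\alpha_k^i=\alpha\}$. The multiplicity of $-\alpha$ as a root of $b_f$ is at least $|I|-1$. It is at least $|I|$, unless $A_k^i=\overline A_k^{\,i}=1/n_k$ for some $i\in I$.*

## 10. Proof of theorem 9.1

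**Part 1).** Let $b$ be admissible. We show that its order at $-\alpha$ is at least each of the integers listed in definition 3.4.

**Consider first a critical cluster $v$.** Apply lemma 2.2 to $I=I_{v^-}$ and to a root in $v$. Then $v$ is a resonant cluster of the $I$-pure germ $f_Q$, and the forms $\ell^i$ of its parent vanish at $-\alpha$ for $i\in I$. Proposition 6.2 gives the order $|I|+1$.

**Consider then an inner vertex $u$, with $I=I_u\ne\emptyset$ and $\lambda_u^I=0$.** In this case $N_u^I=a^I$, so $\alpha a^i=1$ for $i\in I$. Take $x^0$ as in lemma 2.2, and a small $y^0$ with $F(x^0,y^0)\ne0$. At $(x^0,y^0)$, the function $f$ is a unit times $\prod_{i\in I}x_i^{a^i}$. Lemma 6.1 gives the order $|I|$.

**Consider finally a node $u$, with $I=I_u$ and $\lambda_u^I\ne0$.** Let $\bar u$ be the largest cluster containing $u$ with $\lambda_{\bar u}^I=\lambda_u^I$. Apply lemma 2.2 to $I$ and to a root in $u$. Then $\bar u$ is a node of $f_Q$, and $I_{\bar u}=I$ for this germ, by (2).

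Apply lemma 3.3 to $f_Q$ and $\bar u$. In case (a), proposition 5.2 gives the order $|I|$. In case (b), proposition 6.2 gives the order $|I|+1$. In case (c), proposition 5.2 gives the order $|I|-1$. It remains to check that, in case (c), the node $u$ is exceptional for $f$.

Let $i$ and $q$ be as in definition 3.2 for $f_Q$. Let $k$ and $k'$ be the numbers of children of $\bar u$ for $f$ and for $f_Q$. Each child for $f$ is a union of children for $f_Q$. With lemma 3.1 applied to $f$, this gives
$$\max(2,q)\le k\le k'\le q+1 .$$
If $k<k'$, then $k=q\ge2$ and $k'=q+1$. The group $G^i$ permutes the $q$ children for $f$ transitively, so they all contain the same number of children for $f_Q$. This is impossible, as $q$ does not divide $q+1$.

Thus the two sets of children coincide, and $\bar u$ is exceptional for $f$. As $\lambda_u^I=\lambda_{\bar u}^I$, the cluster $u$ is contained in none of these children. So $u=\bar u$.

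**Part 2).** Choose $N$ so that every binomial involving $T$ in the denominator of $Z_{\rm mot}$ divides one of the $1-\mathbf L^{-N\alpha}T^N$, and so that $N\alpha$ is an integer whenever $\mu(\alpha)>0$. By proposition 7.2, the product in the statement has no pole in $T$, for any real value $L>1$. It is therefore a polynomial $H(\mathbf L,T)$ in $T$, with coefficients in $\mathbf Q(\mathbf L)$.

**Part 3).** As $L\to1$, one has $1-L^{-N(s+\alpha)}\sim N(s+\alpha)(L-1)$. So $\beta_fZ_{\rm top}$ is a constant multiple of a coefficient of the Laurent expansion of $H(L,L^{-s})$ at $L=1$. All these coefficients are polynomials in $s$.

**Part 4).** Fix $x^0\in K^d$. Cover the fibre over $x^0$ of the support of $\varphi$ by finitely many small discs centred at points $y^0$ of that fibre. Two discs are nested or disjoint, so we may take them disjoint. Choose them, and then a ball around $x^0$, so small that the resulting boxes cover the support over the ball, that $\varphi$ is constant on each box, and that on each box either $\omega(f)$ is constant or proposition 8.1 applies at $(x^0,y^0)$.

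Finitely many disjoint such balls cover the projection of the support. So the $\alpha$-order of $Z_{\varphi,\chi}$ is at most the largest of the numbers $\mu(\alpha)$ attached to finitely many germs of $f$. We conclude by part 1). □

## 11. Proofs of the corollaries

**Proof of corollary 9.2.** Let $m_1,\dots,m_p$ be positive integers, and put $f=\prod f_j^{m_j}$. This germ is quasi-ordinary, and its topological zeta function is $Z_{\rm top}(m_1s,\dots,m_ps)$. The polynomial $b(m_1s,\dots,m_ps)$ is admissible for $f$, with $h=f_1\cdots f_p$. By parts 1) and 3) of theorem 9.1, the restriction of $bZ_{\rm top}$ to the line $\mathbf C\cdot(m_1,\dots,m_p)$ is a polynomial.

A polar hyperplane of $bZ_{\rm top}$ would have an equation $\nu+\sum N_js_j=0$, with $\nu>0$ and $N_j\ge0$. The lines above meet it in a Zariski dense set. One of them would meet it at a point where the reduced numerator of $bZ_{\rm top}$ does not vanish, which is a contradiction. (A similar reduction to one variable is used in [T 26].) □

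**Proof of corollary 9.3.** The nodes at distance $k$ from $o$ have $\lambda=A_k$ and $M=n_k\cdots n_J$, and each has $n_k$ children, all conjugate (see [L 88]). The recursion defining $N_v$ gives $N=M\overline A_k$. So $I_u=I$ for such a node $u$.

If $u$ is exceptional, the conjugacy of its children forces $M_0=0$ and $q=n_k$ in (5). Then $A_k^i=\overline A_k^{\,i}=1/n_k$ for some $i\in I$. We conclude by theorem 9.1. □

## 12. Comparison with the case of plane curves

When $d=1$, every germ is quasi-ordinary, and theorem 9.1 contains Loeser's theorem. An exceptional node then contributes nothing to $\beta_f$. It corresponds to a divisor which is a rupture divisor for $xf$ but not for $f$.

When $d\ge2$, an exceptional node may give a true pole. For $f=y^q-x_1\cdots x_d$ with $q\ge2$, one has $\beta_f=(s+1)\big(s+\frac{q+1}q\big)^{d-1}$, and (9) gives:
$$Z_{\rm top}(s)=\frac1{1+qs}+\frac{(q-1)s}{(1+s)(1+qs)\big(s+\frac{q+1}q\big)^{d-1}} .$$
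So the bound is attained, although the generic transversal curves of the hyperplanes $x_i=0$ are smooth. For $d=2$, poles which do not come from transversal sections were already singled out in [ACLM 05], where they were related to the monodromy at the origin.

The two kinds of nodes may occur together. For the germ with root $(x_1x_2x_3)^{1/2}+(x_1x_2x_3)^{3/4}$, one finds:
$$\beta_f(s)=(s+1)\big(s+\tfrac34\big)^2\big(s+\tfrac7{10}\big)^3 .$$
Its generic transversal curves are of type $y^2-x^5$. They account only for a simple root $-\frac7{10}$, and not for the root $-\frac34$.

We do not claim that each root of $\beta_f$ is a pole of a given zeta function, since the contributions of different vertices might cancel. Nor does the argument extend as it stands to arbitrary hypersurfaces by Jung's method. A resolution of the discriminant replaces $dx$ by a monomial multiple of it, and the inequality of lemma 3.1, on which the trichotomy of lemma 3.3 rests, is then lost.
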